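\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist{noitemsep,topsep=3pt,parsep=3pt}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1.}}

\begin{document}
\title{Distributed MIS Needs $(\log\log n)^{\Omega(1)}$ Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove lower bounds on the energy complexity of the maximal independent set problem (MIS) in distributed message passing. Here nodes may sleep, and the energy complexity is the largest number of rounds in which any one node is awake. Randomized algorithms with energy $O(\log\log n)$ are known, and it was open whether constant energy suffices.

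We show that every randomized MIS algorithm needs energy $\Omega((\log\log n/\log\log\log n)^{1/3})$, and that every deterministic one needs $\Omega((\log n/\log\log n)^{1/3})$. Both bounds hold on forests, with unlimited message size and unlimited time, and both also hold for maximal matching. Together with known algorithms, they determine the energy complexity of MIS up to a polynomial: it is $(\log\log n)^{\Theta(1)}$ with randomization and $(\log n)^{\Theta(1)}$ without. In terms of the maximum degree $\Delta$, we obtain a deterministic bound of $\Omega(\log\Delta/\log\log\Delta)$, which nearly matches the known $O(\log\Delta+\log^*n)$ algorithm.
\end{abstract}

\section{Introduction and Related Work}

This paper shows that a maximal independent set (MIS) cannot be computed with constant energy per node, no matter how much time the algorithm is given.

Letting nodes sleep makes a large difference for this problem. The fastest known algorithms for general graphs take $O(\log n)$ rounds~\cite{Lub86,ABI86}, and this is nearly optimal~\cite{KS26}. Yet there are algorithms in which no node is awake for more than $O(\log\log n)$ rounds~\cite{DMP23,GP23}. Lower bounds on time do not tell us how much further the energy can drop. They rest on the fact that information travels one hop per round, whereas a message can be relayed along an arbitrarily long path by nodes that each wake up only twice. Dufoulon, Moses Jr., and Pandurangan~\cite{DMP23} asked whether $O(\log\log n)$ is optimal, and Ghaffari and Portmann~\cite{GP23} asked for any $\omega(1)$ lower bound. We answer the second question, and show that the $O(\log\log n)$ bound can be improved at most polynomially.

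\subsection{Setup}

\paragraph{Distributed Model}
We use the synchronous $\mathsf{LOCAL}$ model. The network is a graph on $n$ nodes with identifiers $1,\dots,n$. A node initially knows $n$, its own identifier, and the identifiers of its neighbors. Messages and local computation are unrestricted. Our lower bounds therefore also apply to the $\mathsf{CONGEST}$ model, to larger identifier ranges, and to nodes with less initial knowledge. For MIS, a node outputs whether it is in the set. For maximal matching, it outputs its partner or declares that it has none.

\paragraph{Time and Energy Complexities}
In each round a node is awake or asleep~\cite{CGP20}. A message is delivered only if both endpoints of its edge are awake. Nodes share a global clock, and a node that goes to sleep chooses the round in which it wakes up again. The \emph{energy complexity}, also called the worst-case awake complexity, is the maximum number of awake rounds of a node. We put no limit on the time complexity, that is, on the total number of rounds.

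\subsection{Prior Work}

We begin with algorithms. The randomized $O(\log\log n)$ bound for MIS is due to Dufoulon, Moses Jr., and Pandurangan~\cite{DMP23} and to Ghaffari and Portmann~\cite{GP23}. The latter achieve it in $O(\log^2 n)$ rounds. If energy is averaged over the nodes, then $O(1)$ suffices~\cite{CGP20,GP22}. Among deterministic algorithms, Barenboim and Maimon~\cite{BM21} achieve energy $O(\log\Delta+\log^*n)$ for MIS on graphs of maximum degree $\Delta$, and $O(\log n)$ for every decidable problem. Balliu, Fraigniaud, Olivetti, and Rabie~\cite{BFOR25} achieve $O(\sqrt{\log n}\cdot\log^*n)$ for MIS.

The known energy lower bounds have other sources of hardness. Global problems such as broadcast and minimum spanning tree need energy $\Omega(\log n)$~\cite{CDH18,AMP22}. Dufoulon, Pandurangan, and Robinson~\cite{DPR26} recently proved polynomial bounds for problems such as diameter and triangle listing, using the bandwidth limit of $\mathsf{CONGEST}$. MIS needs energy $\Omega(\log n)$ in radio networks~\cite{BDD25}, but that model has collisions. We know of no published superconstant energy lower bound for MIS or maximal matching in message passing. The round complexity of both problems is understood much better, in large part through round elimination~\cite{BBH19,BBKO22}.

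\subsection{Our Results}

Our first result concerns randomized algorithms. It covers Monte Carlo algorithms with constant success probability, as well as Las Vegas algorithms measured by their expected maximum energy.

\begin{theorem}\label{thm:rand}
There is a constant $\varepsilon>0$ such that, for all sufficiently large $n$, there is a distribution over $n$-node forests with the following property. Run any randomized algorithm for MIS or for maximal matching, possibly with shared randomness, on a forest from this distribution. With probability at least $1-e^{-\sqrt n}$, it fails to produce a solution or keeps some node awake for more than
\[
\varepsilon\left(\frac{\log\log n}{\log\log\log n}\right)^{1/3}
\]
rounds.
\end{theorem}

For deterministic algorithms the bound is exponentially larger.

\begin{theorem}\label{thm:det}
Every deterministic algorithm for MIS or for maximal matching on $n$-node forests of maximum degree at most $\Delta$ has energy complexity
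\[
\Omega\left(\min\left\{\frac{\log\Delta}{\log\log\Delta},\ \left(\frac{\log n}{\log\log n}\right)^{1/3}\right\}\right).
\]
\end{theorem}

Thus randomization provably reduces the energy complexity of MIS exponentially. Moreover, the MIS algorithm of~\cite{BM21} is optimal up to a factor $O(\log\log\Delta)$ whenever $\log^*n\le\log\Delta\le(\log n)^{1/3}$. We do not determine the exact exponents in terms of $n$.

Both theorems follow from one combinatorial statement. We write $\alpha(G)$ for the independence number of $G$. A \emph{subtree} of $G$ is a subgraph that is a tree.

\begin{theorem}\label{thm:core}
There is an absolute constant $c$ for which the following holds. Let $k\ge2$, and let $G=(V,E)$ have girth greater than $9k^2$. Suppose that a deterministic algorithm of energy complexity $k$, which may depend on $G$, solves MIS on every subtree of $G$, or solves maximal matching on every subtree of $G$. Then $|V|\le k^{ck}\alpha(G)$.
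\end{theorem}

\paragraph{Proof Idea}
Consider first an MIS algorithm that never sleeps. Call the edge from $v$ to its neighbor $w$ safe if a player who builds the tree behind $w$, round by round, can keep $w$ out of the MIS regardless of what happens on the side of $v$. We simulate the algorithm on $G$. Whenever the true message of $w$ would make an edge unsafe, we discard $w$ and give $v$ a safe message instead. A discarded node can be forced into the MIS by a player on the side of $v$. Two such strategies can be played together at adjacent nodes, so the discarded nodes are nearly independent, and there are few of them. The surviving nodes have only safe edges. They must all join the MIS, which is impossible.

Sleeping creates two difficulties. First, the trees built by the players must stay shallow, although information can travel far. Even silence is a problem, since it might only be producible by a deep tree. Second, two forcing strategies can run on different clocks. One may finish, having built a deep tree, before the other has started, and this voids the guarantee of the other. We handle the first difficulty by showing that wake-up schedules can be aligned on a large set of nodes. We handle the second by running forcing strategies at all discarded nodes at once, and finding an edge at which they stay in step.

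Games in which two players build the two sides of an edge are due to Marks~\cite{Mar16}. Brandt et al.~\cite{BCG22} brought them to the $\mathsf{LOCAL}$ model, together with the use of a high-girth graph to supply identifiers. Working inside a fixed graph that the nodes know is also the approach of~\cite{BBBO24}. The passage to randomized algorithms adapts the argument of Chang, Kopelowitz, and Pettie~\cite{CKP19}.

\section{Histories and Schedules}\label{sec:tools}

This section develops the tools for Theorem~\ref{thm:core}. Until that theorem is proved, we fix $k$, $G$, and the algorithm, and we set
\[
D_m=(2k+1)(m+1)\quad(-1\le m\le k),\qquad K=2(k+1)k^k,\qquad M=2K(2k)^k .
\]
Note that $M=k^{O(k)}$. We first describe how partial executions are realized on shallow trees, and then how to deal with wake-up times.

\subsection{Histories and Branches}

\paragraph{The Two Problems}
For MIS, a node is \emph{exposed} if it joins the set, and it is \emph{harmless} to a neighbor if it does not join. For matching, a node is \emph{exposed} if it declares that it has no partner, and it is \emph{harmless} to a neighbor $v$ if it outputs a partner other than $v$. \emph{Harmful} means not harmless. We use only three facts.
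\begin{enumerate}[label=(P\arabic*)]
\item In a correct solution, a node is exposed if all its neighbors are harmless to it.
\item In a correct solution, no two adjacent nodes are exposed.
\item A node whose output is harmful to two different neighbors is exposed.
\end{enumerate}

\paragraph{Histories}
By adding dummy wake-ups and dummy messages, we may assume that each node wakes up exactly $k$ times, and that an awake node sends a message to each neighbor. We write $\bot$ for silence. We extend the algorithm arbitrarily, in this form, to situations that occur on no subtree of $G$.

A \emph{history} of length $j$ for a node $w$ consists of its input, which is its set of neighbors, and of what it receives on each edge at its first $j$ wake-ups. We call these wake-ups \emph{recorded}. The history determines the wake-up times $t_1(w)<\dots<t_{j+1}(w)$ and the messages sent at these times. We say that it \emph{prescribes} the behavior of $w$ up to and including time $t_{j+1}(w)$. A history of length $k$ also determines the output. We set $t_0(w)=0$ and $t_{k+1}(w)=\infty$.

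A \emph{transcript} of length $m$ for an ordered pair $(v,w)$ of adjacent nodes is a sequence $(t_r,a_r,b_r)_{r\le m}$ with increasing times $t_r$. The pair $(t_r,a_r)$ is a \emph{question}: $v$ is awake at time $t_r$ and sends $a_r$ to $w$. The \emph{answer} $b_r$ is the message of $w$ at that time, or $\bot$. By convention, the last question of an empty transcript is at time $0$. A history of $v$ contains one transcript for each neighbor.

Two histories of equal length, for adjacent nodes, \emph{agree} if every answer recorded by one node is the message that the other sends at that time. If the other has no recorded wake-up at that time, the answer must be $\bot$.

\paragraph{Branches}
A \emph{$(v,w)$-branch} is a subtree of $G$ that is rooted at $w$ and does not contain $v$. Its depth is measured from $w$. When we run the algorithm on it, $w$ treats $v$ as one more neighbor. We will attach branches to a node or to the two ends of an edge. Everything built in this way has radius at most $D_k+2$, and the girth exceeds $2(D_k+2)$. So the pieces are always disjoint, and the result is a subtree of $G$.

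A $(v,w)$-branch \emph{explains} a transcript for $(v,w)$ if it gives the listed answers when $v$ asks the listed questions and is silent at all other times. Such a branch also gives an answer to any further question, and it explains the transcript extended in this way.

A $(w,v)$-branch \emph{poses} a list of $m$ questions \emph{against} answers $b_1,\dots,b_{m-1}$ if the following holds. When its root $v$ receives $b_r$ from $w$ at its $r$-th wake-up, for each $r<m$, the first $m$ questions of $v$ to $w$ are those on the list.

A history of $w$ has \emph{depth} at most $d$ if each of its transcripts is explained by a branch of depth at most $d$. Given a neighbor $v$, attach such branches to $w$ on all edges except $wv$. The result is a $(v,w)$-branch of depth at most $d+1$, which we call the \emph{side of $w$}. The neighbor $v$ will be clear from the context.

Finally, a transcript $\pi$ for $(v,w)$ \emph{fits} a history $H$ of $w$ if two conditions hold. All answers in $\pi$ are prescribed by $H$. And, up to the time of the last question of $\pi$, all answers from $v$ recorded in $H$ are those given by the questions of $\pi$, with $\bot$ at times when $\pi$ has no question.

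\begin{lemma}\label{lem:replay}
Let $w$ have a history $H$ of depth at most $D_k$, and let $v$ be a neighbor of $w$.
\begin{enumerate}[label=(\alph*)]
\item Consider a run in which each edge of $w$ either leads to a branch that explains its transcript, or delivers the recorded answers at all recorded times before $\tau$. Then $w$ behaves as $H$ prescribes, up to and including time $\tau$.
\item Against the recorded answers, the side of $w$ poses the questions that $H$ prescribes for $v$. It also explains every transcript for $(v,w)$ that fits $H$.
\item If $H$ has length $k$ and agrees with a history of $v$ of depth at most $D_k$, then $v$ and $w$ are not both exposed.
\end{enumerate}
\end{lemma}
\begin{proof}
What a node sends in a round depends only on what it received in earlier rounds. As long as $w$ has behaved as prescribed, each explaining branch has seen the recorded questions, and so it returns the recorded answer. Induction over time gives (a). Both claims in (b) are instances of (a). For (c), join the two sides by the edge $vw$. The same induction, applied to both nodes at once, shows that both follow their histories on this subtree. Now apply (P2).
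\end{proof}

\subsection{Aligning Schedules}

We will grow histories for many nodes together, one wake-up at a time and without regard to the order of real time. This only makes sense on edges whose endpoints do not meet at wake-ups with different indices. The next definition keeps track of such edges.

\begin{definition}
A \emph{configuration} of length $j$ on $S\subseteq V$ gives each $w\in S$ the following:
\begin{itemize}
\item a history of length $j$;
\item sets $F_1(w),\dots,F_j(w)$ of \emph{forbidden times}, where $F_r(w)$ consists of at most $k^2$ times later than $t_r(w)$;
\item a set $X(w)$ of at most $(k^2+1)M$ \emph{excluded} neighbors.
\end{itemize}
Each edge of $G[S]$ must appear in the inputs of both endpoints, unless one endpoint excludes the other. An edge $vw$ of $G[S]$ is \emph{clean} if
\begin{enumerate}[label=(C\arabic*)]
\item neither endpoint excludes the other,
\item $t_r(v)\ne t_{r'}(w)$ for all distinct $r,r'\in\{1,\dots,j\}$, and
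\item $t_r(v)\notin F_{r'}(w)$ and $t_r(w)\notin F_{r'}(v)$ for all $1\le r\le r'\le j$.
\end{enumerate}
\end{definition}

\emph{Stage $j$} extends a configuration from length $j-1$ to length $j$. At its start, the times $t_j$ and the $j$-th questions are already determined. We choose the answers and the sets $F_j$, and we may enlarge the sets $X$. An edge that is not clean never becomes clean again.

An edge is \emph{aligned} in stage $j$ if it is clean at the start of the stage and still satisfies (C2) when the times $t_j$ are included. On such an edge, the \emph{natural answer} of $w$ to $v$ is the $j$-th message of $w$ if $t_j(w)=t_j(v)$, and $\bot$ otherwise. By (C2), the two histories agree on a clean edge that has received only natural answers. We also define the set of \emph{late times}
\[
L(v,w)=\{t_r(v): r\le j,\ t_r(v)>t_j(w)\}.
\]
If $L(v,w)$ intersects $F_j(w)$, then $vw$ is not clean after the stage.

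Our first lemma says that clean edges cannot be avoided.

\begin{lemma}\label{lem:hash}
If a configuration on $S$ has no clean edge, then $|S|\le k^{O(k)}\alpha(G)$.
\end{lemma}
\begin{proof}
Let $x=(k^2+1)M$. A digraph of outdegree at most $x$ is $(2x+1)$-colorable. So there is a set $S'\subseteq S$ of at least $|S|/(2x+1)$ nodes, none of which excludes another.

Let $p=1/(2k^4)$. Label all times independently, using each label $r\in\{1,\dots,k\}$ with probability $p$, and the label $\infty$ otherwise. Keep a node $w\in S'$ if each recorded time $t_r(w)$ has label $r$, and each forbidden time of $w$ that is not a recorded time has label $\infty$. A node has at most $k^3$ forbidden times, so it is kept with probability at least $p^k(1-k^4p)=p^k/2$.

Suppose that adjacent nodes $v$ and $w$ are both kept. Then (C2) holds, because times with different indices have different labels. Every time in $F_{r'}(w)$ is later than $t_{r'}(w)$, so its label exceeds $r'$. The same is true for $v$, and (C3) follows. The edge would thus be clean. Hence the kept nodes are independent in $G$, and taking expectations gives $|S'|\,p^k/2\le\alpha(G)$.
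\end{proof}

The second lemma shows that natural answers can be produced by shallow trees. The difficult case is that of a node $v$ that wakes up long after its neighbor $w$. Then we need a shallow branch in which $w$ stays silent at the right times. To find one, we show all such neighbors to $w$ simultaneously, so that $w$ cannot single out any one of them.

\begin{lemma}\label{lem:silence}
Let $N$ be a set of neighbors of $w$ in stage $j$. Suppose that the histories of $w$ and of all $v\in N$ have depth at most $d\le D_k-2$. Suppose also that each edge $vw$ with $v\in N$ is aligned, and that the histories agree on it. Then there is a set $F$ of fewer than $k$ times, all later than $t_j(w)$, with the following property. If $v\in N$ and $L(v,w)\cap F=\emptyset$, then the transcript for $(v,w)$, extended by the $j$-th question and the natural answer, is explained by a branch of depth at most $d+2$.
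\end{lemma}
\begin{proof}
If $t_j(v)\le t_j(w)$, then agreement and alignment imply that the extended transcript fits the history of $w$. So the side of $w$ explains it.

Let $N'$ be the set of the other nodes of $N$. For $v\in N'$, the transcript for $(w,v)$ fits the history of $v$, so the side of $v$ explains it. Build a tree $T$ by attaching to $w$ the side of each $v\in N'$, and an explaining branch of depth at most $d$ on every other edge. In the run on $T$, the node $w$ follows its history by Lemma~\ref{lem:replay}(a). Let $F$ be the set of its wake-up times after $t_j(w)$ in this run.

Now take $v\in N'$ with $L(v,w)\cap F=\emptyset$. Up to time $t_j(w)$, the answers of $w$ to $v$ in this run are the recorded ones, by agreement and alignment. At the times in $L(v,w)$, the node $w$ is asleep, and the recorded or natural answer is indeed $\bot$. By Lemma~\ref{lem:replay}(a), $v$ follows its history, so the edge carries exactly the extended transcript. Removing the side of $v$ from $T$ leaves a branch of depth at most $d+2$ that explains it.
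\end{proof}

The last tool is a statement about set systems. Its proof uses the standard passage to a spread subfamily from the study of sunflowers; see~\cite{ALWZ21}.

\begin{lemma}\label{lem:spread}
Let $(L_v)_{v\in Q}$ be a finite family of sets, each of size at most $k$. At least one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item Some $Z\subseteq\bigcup_v L_v$ with $|Z|\le k^2$ intersects $L_v$ for all but at most $M$ indices $v$.
\item There is a set $\mathcal C\subseteq Q$ with $|\mathcal C|\le kM$ such that every set of fewer than $k$ elements is disjoint from $L_v$ for at least $K$ indices $v\in\mathcal C$.
\end{enumerate}
\end{lemma}
\begin{proof}
We try to find $k$ pairwise disjoint \emph{cores}, each of size at most $k$. Let $Z$ be the union of the cores found so far. If at most $M$ of the sets avoid $Z$, then (a) holds. Otherwise, let $P$ consist of $M$ indices whose sets avoid $Z$, and write $P_Y=\{v\in P: Y\subseteq L_v\}$. The next core is an inclusion-maximal set $Y$ with $|P_Y|\ge M/(2k)^{|Y|}$. It exists because the empty set qualifies.

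Since $P_Y$ is nonempty, $Y$ avoids $Z$ and $|Y|\le k$. Thus $|P_Y|\ge 2K$. By maximality, an element outside $Y$ lies in $L_v$ for fewer than $|P_Y|/(2k)$ indices $v\in P_Y$. So a set of fewer than $k$ elements that avoids $Y$ also avoids at least $K$ of these sets.

If we find $k$ cores, then any set of fewer than $k$ elements avoids one of them. The union of the $k$ families $P_Y$ then satisfies (b).
\end{proof}

\section{The Deterministic Lower Bound}

In this section we prove Theorems~\ref{thm:core} and~\ref{thm:det}. After defining the game on an edge, we proceed in two phases. The first phase simulates the algorithm while keeping all edges safe, and it discards the nodes that prevent this. The second phase shows that few nodes are discarded.

\subsection{The Game}

The game for $(v,w)$ has $k$ rounds, one for each wake-up of $v$. One player asks the questions, the other gives the answers, and both must be able to back up their moves with shallow branches. The answering player wants $w$ to be harmless to $v$.

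Let $\pi$ be a transcript of length $m<k$ for $(v,w)$. A further question is \emph{admissible} if some $(w,v)$-branch of depth at most $D_m+1$ poses the questions of $\pi$, followed by this question, against the answers of $\pi$.

\begin{definition}\label{def:safe}
We define \emph{safe} transcripts for $(v,w)$ by backward induction on their length.
\begin{itemize}
\item A transcript of length $k$ is safe if it is explained by a branch of depth at most $D_k$ in which, in the run against its $k$ questions, the output of $w$ is harmless to $v$.
\item A transcript of length $m<k$ is safe if it is explained by a branch of depth at most $D_m$, and every admissible question has an answer for which the extended transcript is safe.
\end{itemize}
\end{definition}

Negating the second item gives the following rule, which is how the asking player forces an outcome.
\begin{quote}
$(\ast)$ If an unsafe transcript of length $m<k$ is explained by a branch of depth at most $D_m$, then there is an admissible question for which every answer yields an unsafe transcript.
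\end{quote}

The next definition connects the two phases. Informally, a node is trapped if many of its neighbors are about to reach unsafe transcripts with it, and it cannot prevent this by choosing when to wake up. The parameter $i$ is the length of these transcripts, and $\rho$ is the index of the next wake-up of the trapped node.

\begin{definition}\label{def:trap}
Let $0\le i\le k$ and $1\le\rho\le\max\{i,1\}$. A set $U\subseteq V$ is \emph{$(i,\rho)$-trapped} if it has a configuration of length $\rho-1$ with the following properties. All histories have depth at most $D_{i-1}$, and they agree on all clean edges. Each $w\in U$ has a set $\mathcal C(w)\subseteq X(w)$ of neighbors from its input, called \emph{candidates}. Each candidate $v$ comes with an unsafe transcript $\pi_v$ of length $i$ for $(v,w)$, and with a $(w,v)$-branch $C_v$ of depth at most $D_{i-1}+1$. Writing $L_v$ for the set of question times of $\pi_v$ that are later than $t_\rho(w)$, we require:
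\begin{enumerate}[label=(T\arabic*)]
\item $C_v$ poses the questions of $\pi_v$ against the answers of $\pi_v$, and it explains the transcript for $(w,v)$ in the history of $w$. The last question of $\pi_v$ is not earlier than $t_{\rho-1}(w)$.
\item Up to time $t_\rho(w)$, the answers in $\pi_v$ are those prescribed by the history of $w$. At the times in $L_v$, they are $\bot$.
\item Every set of fewer than $k$ times is disjoint from $L_v$ for at least $K$ candidates $v$.
\end{enumerate}
\end{definition}

\subsection{Phase I: Keeping All Edges Safe}

The aim of this phase is to account for every node of $G$, either as a survivor or as a member of a trapped set.

\begin{lemma}\label{lem:phase1}
The set $V$ can be partitioned into a set of at most $k^{O(k)}\alpha(G)$ nodes and at most $k^2+1$ trapped sets.
\end{lemma}

We maintain a configuration on a shrinking set of \emph{active} nodes, with two invariants:
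\begin{enumerate}[label=(S\arabic*)]
\item every transcript in the history of an active node is safe;
\item every clean edge between active nodes has received only natural answers.
\end{enumerate}
By (S1), the histories have depth at most $D_i$ after stage $i$. By (S2), they agree on clean edges. Discarded nodes are placed in sets $U_{i,\rho}$.

\paragraph{Initialization}
For each $w\in V$, let $Q_0(w)$ be the set of its neighbors $v$ in $G$ for which the empty transcript for $(v,w)$ is unsafe. If $|Q_0(w)|>M$, we place $w$ in $U_{0,1}$. All other nodes are active, with $X(w)=Q_0(w)$. Their inputs come from the subgraph induced by the active nodes, after deleting all edges $vw$ with $v\in Q_0(w)$. Both invariants hold.

\paragraph{Stage $i$}
For $i=1,\dots,k$, we do the following. For an active node $w$, let $Q(w)$ be the set of active neighbors $v$ such that $vw$ is aligned and the natural answer of $w$ would make the transcript for $(v,w)$ unsafe. Call this unsafe transcript $\pi_v$.

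By alignment, $t_i(v)$ is none of $t_1(w),\dots,t_{i-1}(w)$. We split $Q(w)$ into classes $Q^1,\dots,Q^i$, putting $v$ in $Q^\rho$ if exactly $\rho-1$ of these times precede $t_i(v)$. If $\rho<i$, then $t_i(v)<t_\rho(w)$ and $L(v,w)$ is empty. We apply Lemma~\ref{lem:spread} to the sets $L(v,w)$, separately for each class.
\begin{itemize}
\item If alternative (b) holds for some class $Q^\rho$, we choose one such $\rho$ and move $w$ to $U_{i,\rho}$. The set $\mathcal C$ from the lemma becomes $\mathcal C(w)$.
\item Otherwise, $w$ stays active. Let $F_i(w)$ be the set $Z$ that alternative (a) gives for $Q^i$; for the other classes, $Z$ is empty. We add to $X(w)$ the at most $kM$ nodes $v\in Q(w)$ for which $L(v,w)$ avoids $F_i(w)$.
\end{itemize}
In the second case, no edge from $w$ to $Q(w)$ is clean after the stage.

It remains to choose the answers for each node $v$ that stays active. If its neighbor $w$ also stays active and $vw$ is clean after the stage, we use the natural answer. This is safe, because $v\notin Q(w)$. On every other edge, we use any answer that keeps the transcript safe. Such an answer exists: the side of $v$ has depth at most $D_{i-1}+1$, so the $i$-th question of $v$ is admissible by Lemma~\ref{lem:replay}(b). Both invariants are thus preserved.

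\paragraph{Analysis}
We check that the discarded nodes are trapped. A neighbor may have reached its unsafe transcript before some of the recorded wake-ups of $w$ took place. In that case we rewind the history of $w$, which is the purpose of the parameter $\rho$.

\begin{lemma}\label{lem:aretrapped}
Each set $U_{i,\rho}$ is $(i,\rho)$-trapped.
\end{lemma}
\begin{proof}
For $w\in U_{0,1}$, take its full neighborhood in $G$ as its input, and let $\mathcal C(w)=X(w)$ consist of $M$ nodes of $Q_0(w)$. Let $\pi_v$ be empty, and let $C_v$ be the single node $v$. All conditions hold, since $M\ge K$.

Now let $i\ge1$. For $w\in U_{i,\rho}$, keep only the first $\rho-1$ wake-ups of its history and the first $\rho-1$ sets of forbidden times. Add $\mathcal C(w)$ to $X(w)$, which then has size at most $M+ikM$. The shortened histories have depth at most $D_{i-1}$. An edge that is clean in this configuration was clean after stage $\rho-1$, so the histories agree on it.

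For a candidate $v$, let $C_v$ be the side of $v$ at the start of stage $i$. It has depth at most $D_{i-1}+1$, and it poses the questions of $\pi_v$. We have $t_{\rho-1}(w)<t_i(v)$, and the histories of $v$ and $w$ agreed at the start of stage $i$. So the shortened transcript for $(w,v)$ fits the history of $v$, and $C_v$ explains it. This proves (T1).

All answers in $\pi_v$ are natural, and the edge is aligned in stage $i$. Hence the answers up to time $t_\rho(w)$ are those prescribed by the shortened history. Later questions exist only if $\rho=i$, and their natural answers are $\bot$. This proves (T2), and it shows that $L_v=L(v,w)$. Finally, (T3) is alternative (b) of Lemma~\ref{lem:spread}.
\end{proof}

\paragraph{Wrap-Up}
Only the survivors remain to be counted.

\begin{proof}[Proof of Lemma~\ref{lem:phase1}]
Let $A$ be the set of nodes that are active after stage $k$, and let $v\in A$. By (S1), each transcript of $v$ is explained by a branch whose root ends up harmless to $v$. Attach these branches to $v$. On the resulting subtree, $v$ follows its history and all its neighbors are harmless to it. By (P1), $v$ is exposed.

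So all nodes of $A$ are exposed, and by Lemma~\ref{lem:replay}(c) there is no clean edge between them. Lemma~\ref{lem:hash} gives $|A|\le k^{O(k)}\alpha(G)$. The other nodes lie in the at most $k^2+1$ sets $U_{i,\rho}$, which are trapped by Lemma~\ref{lem:aretrapped}.
\end{proof}

\subsection{Phase II: Bounding the Trapped Sets}

In this phase we no longer care about safety. We let the candidates play their forcing strategies, so that every trapped node ends up exposed.

\begin{lemma}\label{lem:phase2}
Every $(i,\rho)$-trapped set $U$ satisfies $|U|\le k^{O(k)}\alpha(G)$.
\end{lemma}

Rule $(\ast)$ applies only while the side of $w$ is shallow enough. But this side contains the branches of the other candidates of $w$, and those of the candidates of its neighbors. We therefore make sure that none of these has progressed further in its game.

\paragraph{Levels and Teams}
We continue the configuration on $U$ through stages $j=\rho,\dots,k$. At some point, each $w\in U$ selects a \emph{team} among its candidates. Each team member holds a list of questions. The common length of these lists after stage $j$ is the \emph{level} $\ell_j(w)$. The level is $i$ until the team is selected, and it never decreases. We put
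\[
\delta_j(w)=D_{\ell_j(w)-1}+2j .
\]
An edge within $U$ is \emph{live} if it is clean and its endpoints have had the same level after every stage so far. Edges to candidates are excluded, so they are never live. For $\rho-1\le j\le k$, we maintain the following after stage $j$.
\begin{enumerate}[label=(I\arabic*)]
\item The histories agree on every live edge.
\item The history of $w$ has depth at most $\delta_j(w)$.
\item Each candidate $v$ of $w$ holds a $(w,v)$-branch $C_v$ of depth at most $D_{\ell_j(w)-1}+1$ that explains the transcript for $(w,v)$.
\item For each team member $v$, the branch $C_v$ poses the list of $v$ against the answers of $w$. The last question on the list is not earlier than $t_j(w)$, unless the list has length $k$. The list and the answers of $w$ form an unsafe transcript. If the last answer is not yet determined, this holds for every possible last answer.
\end{enumerate}
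For $j=\rho-1$, these hold by Definition~\ref{def:trap}.

\paragraph{Stage $j$}
Each node $w\in U$ performs three steps.
\begin{enumerate}
\item \emph{Selecting the team.} Suppose that the team has not been selected yet. A candidate $v$ is \emph{due} if the last question of $\pi_v$ lies in $[t_{j-1}(w),t_j(w))$, and $w$ is asleep at all times in $L_v$. If at least $2k^k$ candidates are due, they become the team, and the list of each member $v$ consists of the questions of $\pi_v$.

\item \emph{Advancing the games.} For each member, tentatively repeat the following while its list has length less than $k$ and its last question is earlier than $t_j(w)$: apply $(\ast)$ to the list with the answers of $w$, and append the resulting question. Let $\ell_j(w)$ be the most frequent final length. Members that reach exactly this length keep their new lists. If such a list has grown, $C_v$ is replaced by the branch that witnesses the admissibility of its last question. All other members leave the team for good and keep their old branches.

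\item \emph{Answering $w$.} Apply Lemma~\ref{lem:silence} with $d=\delta_{j-1}(w)$ to the neighbors whose edges are aligned and were live at the start of the stage. Let $F_j(w)$ be the resulting set. Once all nodes have done this, give natural answers on the edges that are still live. On the edge to a candidate $v$, use the answer of $C_v$. On each other edge, use the answer of an explaining branch of depth at most $\delta_{j-1}(w)$.
\end{enumerate}
After stage $k$, we perform a \emph{closing step}. It consists of Steps 1 and 2 with $j=k+1$, where $t_{k+1}(w)=\infty$.

\paragraph{Analysis}
The main point is that $(\ast)$ is always available in Step 2.

\begin{lemma}\label{lem:invariants}
All steps, including the closing step, are well defined, and (I1)--(I4) are maintained.
\end{lemma}
\begin{proof}
Assume that the invariants hold after stage $j-1$, where $j\le k+1$. If $v$ is due, then by (T2) the answers in $\pi_v$ are exactly the answers of $w$. Its branch is still the original $C_v$. So by (T1), new members satisfy (I4) for $j-1$.

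For Step 2, note that the root of a branch hears $w$ only when it is itself awake. Suppose that a branch poses a list against the answers of $w$, and that we run it against the questions of $w$. Then its root follows the list up to the last question, and for all time if the list has length $k$. By (I3) and (I4), the answers that $w$ has recorded from a member are therefore exactly those given by its list. Appended questions are later than $t_{j-1}(w)$, so this stays true as the list grows. In particular, a replacement branch again explains the transcript for $(w,v)$.

Now consider a list of length $m\ge\ell_{j-1}(w)$ whose last question is earlier than $t_j(w)$. All answers of $w$ to it are determined, and they form an unsafe transcript with the list. By the previous paragraph, this transcript fits the history of $w$. So it is explained by the side of $w$, whose depth is at most
\begin{equation}\label{eq:budget}
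\delta_{j-1}(w)+1\;\le\;D_{\ell_{j-1}(w)-1}+2k+1\;=\;D_{\ell_{j-1}(w)}\;\le\;D_m .
\end{equation}
If $m<k$, rule $(\ast)$ applies. It yields a question all of whose answers are unsafe, posed by a branch of depth at most $D_m+1$. Together with the stopping condition of Step 2, this establishes (I3) and (I4) for $j$. The answers given in Step 3 preserve (I3).

In Step 3, the endpoints of a live edge have the same value of $\delta_{j-1}$, and this value is at most $D_k-2$. So Lemma~\ref{lem:silence} applies. If an edge $wy$ is still live after the stage, then $L(w,y)$ avoids $F_j(y)$. The natural answer of $y$ to $w$ is then explained at depth $\delta_{j-1}(w)+2\le\delta_j(w)$. Edges to candidates are explained at depth $D_{\ell_j(w)-1}+1\le\delta_j(w)$, and all other edges at depth $\delta_{j-1}(w)$. This proves (I2). Invariant (I1) holds because live edges receive natural answers.
\end{proof}

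\begin{lemma}\label{lem:exposed}
In its final history, every $w\in U$ is exposed.
\end{lemma}
\begin{proof}
The node $w$ has fewer than $k$ wake-ups after $t_\rho(w)$. By (T3), there are at least $K=(k+1)\cdot2k^k$ candidates $v$ such that $w$ is asleep at all times in $L_v$. By (T1), the last question of each of them lies in one of the at most $k+1$ intervals examined in Step 1. Hence a team is selected, at the latest in the closing step.

The team starts with at least $2k^k$ members. The final lengths in Step 2 lie in $\{1,\dots,k\}$, so each of the at most $k$ stages keeps at least a $1/k$ fraction of the team. In the closing step, all lists reach length $k$ and no member is lost. So at least two members remain.

Let $v$ be one of them. Its list and the answers of $w$ form an unsafe transcript of length $k$. As in~\eqref{eq:budget}, the side of $w$ explains this transcript and has depth at most $D_k$. All answers that $w$ has recorded from $v$ are given by the list, so in this run $w$ follows its entire history. By Definition~\ref{def:safe}, the output of $w$ is harmful to $v$. Since this holds for two members, (P3) shows that $w$ is exposed.
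\end{proof}

\paragraph{Wrap-Up}
We can now count the trapped nodes in the same way as the survivors.

\begin{proof}[Proof of Lemma~\ref{lem:phase2}]
The final histories have depth at most $D_{k-1}+2k\le D_k$. By (I1), Lemma~\ref{lem:exposed}, and Lemma~\ref{lem:replay}(c), no edge is live after stage $k$. Partition $U$ according to the sequence of levels. There are at most $(k+1)^k$ parts, and within a part every clean edge would be live. By Lemma~\ref{lem:hash}, each part has at most $k^{O(k)}\alpha(G)$ nodes.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
By Lemmas~\ref{lem:phase1} and~\ref{lem:phase2}, $V$ is the union of at most $k^2+2$ sets, each of size at most $k^{O(k)}\alpha(G)$.
\end{proof}

To apply the theorem, we need graphs of high girth with small independent sets. They are provided by the classical argument of Erd\H{o}s~\cite{Erd59}, which we repeat for the parameters we need.

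\begin{lemma}\label{lem:erdos}
For every sufficiently large integer $d$ and every $g\ge3$, there is a graph $G=(V,E)$ with $|V|\le d^{g+1}$, maximum degree at most $16d$, girth greater than $g$, and $\alpha(G)\le2|V|/\sqrt d$.
\end{lemma}
\begin{proof}
Take $N=d^{g+1}$ vertices, and include each edge independently with probability $d/N$. The expected number of cycles of length at most $g$ is at most $d^g\le N/16$. The expected number of vertices of degree above $16d$ is also at most $N/16$. So each of these numbers exceeds $N/4$ with probability at most $1/4$. For $a=\lceil N/\sqrt d\rceil$, an independent set of size $a$ exists with probability at most
\[
\binom Na e^{-\frac dN\binom a2}\le\bigl(e\sqrt d\,e^{-\sqrt d/4}\bigr)^a<1/4 .
\]
Fix an outcome that avoids all three events. Delete the vertices of high degree and one vertex of each short cycle. At least $N/2$ vertices remain.
\end{proof}

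\begin{corollary}\label{cor:graph}
For every $k\ge2$, there is a graph $G_k$ with $2^{O(k^3\log k)}$ vertices and maximum degree $2^{O(k\log k)}$ such that no deterministic algorithm of energy complexity $k$ solves MIS on all subtrees of $G_k$. The same holds for maximal matching.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:erdos} with $g=9k^2$ and a value $d=k^{O(k)}$ such that $\sqrt d>2k^{ck}$. The resulting graph violates the conclusion of Theorem~\ref{thm:core}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
We may assume that $n$ and $\Delta$ exceed a suitable constant. By Corollary~\ref{cor:graph}, there is a $k$ of the order claimed in the theorem such that $G_k$ has at most $n$ vertices and maximum degree at most $\Delta$. Every subtree of $G_k$ becomes an $n$-node forest when we add isolated nodes. An algorithm of energy complexity at most $k$ for these forests would contradict the corollary.
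\end{proof}

The added nodes play no role in this proof. So if the nodes are only told that $n$ is an upper bound on the size of the network, the same lower bound holds on connected trees.

\section{The Randomized Lower Bound}

We now transfer the bound to randomized algorithms. The idea is to make $G_k$ so small that a random subtree has a noticeable chance of defeating any fixed deterministic algorithm, and then to use many independent copies.

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
Let $k=\lceil\varepsilon(\log\log n/\log\log\log n)^{1/3}\rceil$, and let $N$ be the number of vertices of $G_k$. If $\varepsilon$ is a small enough constant and $n$ is large, Corollary~\ref{cor:graph} gives $N^2\le\frac14\log_2n$. Thus $G_k$ has at most $2^{N^2}\le n^{1/4}$ subtrees.

Form $q=\lfloor n/N\rfloor$ disjoint blocks of $N$ identifiers, and identify each block with the vertex set of $G_k$. In each block, independently choose a uniformly random subtree. All remaining nodes are isolated. This defines the distribution.

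Fix all random bits of the algorithm, both shared and private. The algorithm is now deterministic, and its execution in a block depends only on the subtree chosen there. Call a subtree \emph{bad} for a block if the algorithm does not output a solution on it, or if one of its nodes is awake more than $k$ times. By Corollary~\ref{cor:graph}, every block has at least one bad subtree. The blocks therefore receive bad subtrees independently, each with probability at least $n^{-1/4}$. For large $n$, the probability that none does is at most
\[
\bigl(1-n^{-1/4}\bigr)^q\le e^{-qn^{-1/4}}\le e^{-\sqrt n}.
\]
A solution on a forest restricts to a solution on each component. So one bad subtree is enough to make the algorithm fail or exceed energy $k$. Averaging over the random bits completes the proof.
\end{proof}

\section{Conclusion and Open Problems}

We have shown that the energy complexity of MIS is polynomial in $\log\log n$ for randomized algorithms and polynomial in $\log n$ for deterministic ones. In particular, energy $O(\log^*n)$ or $\mathrm{poly}(\log\log\log n)$ is impossible, even on forests and with unlimited time. The same lower bounds hold for maximal matching.

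The most direct question left open is the exact exponent. Our $1/3$ comes from three factors of $k$ in the logarithm of the size of $G_k$: the game has $k$ rounds, the depth budget grows by $\Theta(k)$ in each round, and the degree is $2^{\Theta(k\log k)}$. Removing one of these factors would nearly match the deterministic MIS algorithm of~\cite{BFOR25}. We do not know whether this is possible.

Two other problems remain. For deterministic maximal matching, the dependence on $\Delta$ could be much larger than our bound, and it has been asked whether it is linear~\cite{FJR26}. For $(\Delta+1)$-coloring, our argument gives no bound, since we know no analogue of (P1)--(P3) for that problem.

\end{document}
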